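\documentclass[aps,prl,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Physical Entropy vs.\ Lyapunov Spectrum, up to Equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This letter determines the coarse-grained entropy $S$ of a $d$-dimensional conservative map, started in one cell of size $e^{-L}$, to leading order in $L$ and throughout the relaxation. For every area-preserving map, and for almost every smooth perturbation of any volume-preserving or symplectic map in any dimension, we prove that $S=\min(\kappa n,dL)+o(L)$ after $n=O(L)$ steps, where $\kappa$ is the sum of the positive Lyapunov exponents. For other initial sizes we obtain an explicit three-stage law. For an arbitrary map we prove two-sided bounds, both attained, and find the optimal time up to which the slope $\kappa$ is guaranteed. Neither ergodicity nor uniform hyperbolicity is assumed.
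\end{abstract}

\pacs{05.45.-a, 05.70.Ln}
\maketitle

Our aim is to prove, and to follow all the way to equilibrium, the relation between two entropies proposed by Latora and Baranger \cite{LB}. One is the Kolmogorov-Sinai (KS) entropy, a rate attached to the dynamics. The other is the coarse-grained entropy $S$ of an evolving distribution. From simulations, those authors concluded that a localized distribution passes through a transient, then a stage in which $S$ grows linearly at the KS rate, and finally saturation. They gave no proof, and they left open the duration of the linear stage and the case of weakly coupled subsystems.

The best one could hope for, starting from one cell of size $e^{-L}$ in dimension $d$, is $S\simeq\min(\kappa n,dL)$ after $n$ steps, with $\kappa$ the sum of the positive Lyapunov exponents. This cannot always be right. For two uncoupled maps the faster one saturates first, and the slope then drops. We show that among symplectic maps with given exponents, uncoupled systems are the worst case. We also show that the failure is exceptional. It never occurs in two dimensions, and in any dimension it is removed, with probability one, by an arbitrarily small smooth change of the map. This change is made once, so the dynamics stays deterministic.

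The usual argument for the slope $\kappa$ linearizes the motion of the whole distribution. As Falcioni, Palatella and Vulpiani stressed \cite{FPV}, it stops at $n\simeq L/\lambda_1$, where $\lambda_1$ is the largest exponent and the distribution becomes macroscopic. They also observed numerically the drop in slope and its removal by coupling, and they doubted that the law is general. The closest theorem we know is due to Gurevich and Komech \cite{GK}. For Anosov maps they proved that the volume of the $e^{-L}$-neighborhood of an evolved ball of radius $e^{-L}$ grows at the rate $\kappa$, provided $n\to\infty$ and $n=o(L)$. Piftankin and Treschev \cite{PT} related the coarse-grained entropy of a density to its Fisher information. Matsumoto and Sasa \cite{MS} recently derived the rate $\kappa$ for weakly stochastic dynamics, in a Gaussian approximation with the same time limit as linearization. The results below cover also the later times, when the distribution has folded many times. The sources of our methods are indicated where they are used.

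Let $M$ be a closed Riemannian manifold of dimension $d\ge2$ with a smooth normalized volume $\mu$. By a \emph{conservative map} we mean an invertible $\mu$-preserving map $f$ such that $f$ and $f^{-1}$ are $C^2$, with bounded first and second derivatives, off a closed set $\mathcal D$. This set may be empty. Its $r$-neighborhood must have volume $O(r^\nu)$ for some $\nu>0$. We write $x_k=f^kx$, and $\Lambda>1$ is a bound for $\|Df^{\pm1}\|$. The Lyapunov exponents $\lambda_1(x)\ge\dots\ge\lambda_d(x)$ exist almost everywhere and add up to zero \cite{Os}. Put $\kappa(x)=\sum_i\lambda_i(x)^+$, where $s^+=\max(s,0)$. Pesin's formula states that the KS entropy of $\mu$, or of its normalized restriction to any invariant set of positive volume, is the corresponding average of $\kappa$ \cite{Pe,KSt}.

A \emph{grid of mesh $r$} is a partition of $M$ into cells of diameter at most $Kr$ and volume at least $r^d/K$, with $K$ fixed. We coarse-grain with a grid $\mathcal Q$ of mesh $e^{-L}$. The initial distribution is uniform on the cell $\mathcal P(x)$ containing $x$ in a grid $\mathcal P$ of mesh $e^{-aL}$, where $a>0$. Thus $a=1$ means that we start from a cell of the coarse-graining size. The entropy of this single history is
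\begin{equation}
S_n(x)=-\sum_{c\in\mathcal Q}p_c\log p_c,\qquad
p_c=\frac{\mu(\mathcal P(x)\cap f^{-n}c)}{\mu(\mathcal P(x))}.
\end{equation}
The information used in \cite{LB} is $dL-S_n+O(1)$. Define two functions of the exponents at $x$:
\begin{align}
U(t)&=\sum_i(1-a+\lambda_it)^+,\\
\Delta(t)&=\min_{0\le\tau\le t}\sum_i\Big[(\lambda_i\tau-a)^++\big(-\lambda_i(t-\tau)-1\big)^+\Big].
\end{align}

\medskip\noindent{\bf Theorem 1.} {\it Let $f$ be any conservative map, let $a>0$, and let $L\to\infty$ with $n/L\to t\in[0,\infty)$. Then, for any choice of grids,
\begin{equation}\label{bounds}
U(t)-\Delta(t)-o(1)\ \le\ S_n/L\ \le\ \min\{U(t),d\}+o(1),
\end{equation}
where the errors are functions of $x$ tending to zero in $L^1(\mu)$.}

\medskip\noindent{\bf Theorem 2.} {\it For each small $\sigma>0$ there is a random volume-preserving $C^\infty$ diffeomorphism $G$ of $M$, with $\|G-\mathrm{id}\|_{C^k}\le C_k\sigma$ for every $k$, which has the following property. For any conservative map $f$, with probability one the map $g=G\circ f$ satisfies
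\begin{equation}\label{law}
S_n/L\ \longrightarrow\ \min\{U(t),d\}\quad\text{in }L^1(\mu)
\end{equation}
for all $a$, all $t$ and all grids. Here the exponents are those of $g$. If $\mu$ is the volume of a symplectic form, $G$ can be taken symplectic.}

\medskip
The law of $G$ does not depend on $f$, so (\ref{law}) is prevalent in the spirit of \cite{HSY}. It contains all three stages. When $\kappa>0$, the function $U$ is convex and piecewise linear. In the first stage its slopes are partial sums of exponents. From $t_1=\max\{(a-1)/\lambda_i:\lambda_i\ne0\}$ onward its slope is $\kappa$. The third stage begins when $U$ reaches $d$, and the second is absent if this happens before $t_1$. For $a=1$ the first stage has zero length on this scale, and (\ref{law}) reads $S_n=\min(\kappa n,dL)+o(L)$.

Theorem 1 has three consequences that need no perturbation. First, $\Delta(t)=0$ exactly when
\begin{equation}
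t\le t_*=\frac{a}{\lambda_1}+\frac1{|\lambda_d|},
\end{equation}
with $t_*=\infty$ if all exponents vanish. So \emph{every} conservative map obeys (\ref{law}) on the set where $t\le t_*(x)$. For a symplectic map with $a=1$, this is twice the time at which linearization fails. The same combination of exponents appears in bounds on the return times of balls \cite{STV}.

Second, suppose the exponents come in pairs $\pm\lambda_i$, as for symplectic maps. The contribution of a pair to the sum defining $\Delta$ is at least $(\lambda_it-1-a)^+$, with equality for all pairs at $\tau=at/(1+a)$. Hence
\begin{equation}\label{pairs}
U-\Delta=\sum_{i\le d/2}\min\big\{2,\ (1-a+\lambda_it)^++(1-a-\lambda_it)^+\big\}.
\end{equation}
For $d=2$ the two bounds in (\ref{bounds}) coincide, so \emph{every two-dimensional conservative map obeys (\ref{law}) at all times}.

Third, entropy is additive for products, so uncoupled two-dimensional maps attain the lower bound (\ref{pairs}). With $a=1$ and $\lambda_1>\lambda_2>0$ their slope drops exactly at $t_*$, before equilibrium. Neither the lower bound nor $t_*$ can therefore be improved for symplectic maps.

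Our proofs also give a statement about the number of cells. They show that $-L^{-1}\log p_c$, for the cell $c$ in which a random point lands, obeys the same bounds as $S_n/L$. Wherever the limit is a known value $F$, a typical history thus has all but a vanishing part of its probability in $e^{FL+o(L)}$ cells, each of probability $e^{-FL+o(L)}$. When the exponents are constant, no averaging over histories is needed in the limit, as was anticipated in \cite{LB}. Otherwise the averaged entropy is $L\int F\,d\mu+o(L)$. For $a=1$ its slope is the KS entropy at least up to the essential infimum of $t_*$.

We come to the proofs. Constants $C,c>0$ do not depend on $L$ or $n$. By the Borel-Cantelli lemma, $\dist(x_k,\mathcal D)$ is bounded below by a constant times a power of $1+k$ for almost every $x$. So for $n=O(L)$ and large $L$,
\begin{equation}\label{safe}
\dist(x_k,\mathcal D)\ge e^{-\sqrt L}\qquad(0\le k\le n).
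\end{equation}
Along such an orbit, an exponentially small separation grows by at most a factor $\Lambda$ per step.

The first step is to measure the orbits that never leave the neighborhood of a given one. The \emph{tube} of length $m$, end radii $r_0,r_1$ and width $r$ is
\[
T(x)=\{y:\ \dist(x,y)\le r_0,\ \ \dist(x_m,y_m)\le r_1,\ \ \dist(x_k,y_k)\le r\ \text{ for }0\le k\le m\}.
\]
The following lemma is a variant of known formulas for exponentially shrinking Bowen balls \cite{Th,BR}. We prove it in the form we need.

\medskip\noindent{\bf Lemma 1.} {\it Let $a,b\ge\delta>0$ and $m/L\to\tau\ge0$. Let $r_0=e^{-aL+o(L)}$, $r_1=e^{-bL+o(L)}$ and $r=e^{-\delta L+o(L)}$. Then for almost every $x$,}
\begin{equation}\label{V}
-L^{-1}\log\mu(T(x))\ \longrightarrow\ V(a,b,\tau)=\sum_i\max\{a,\ b+\lambda_i\tau\}.
\end{equation}

\noindent{\it Proof.} If $\tau=0$, the tube contains a ball of radius $\Lambda^{-m}\min(r_0,r_1,r)$ and has volume at most $C\min(r_0,r_1)^d$, which gives (\ref{V}).

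Let $\tau>0$. In the coordinates $v_k=\exp_{x_k}^{-1}y_k$ the map reads
\[
v_{k+1}=D_kv_k+N_k(v_k),\qquad D_k=Df(x_k),\qquad N_k(0)=0.
\]
Cut off $N_k$ between $|v|=r$ and $|v|=2r$. It is then defined on the whole tangent space with $\|DN_k\|\le Cr$, and the tube is unchanged.

Put $\rho=(a-b)/\tau$. Let $E^+$ be the sum of the Oseledets spaces with exponent larger than $\rho$, and $E^-$ the sum of the others. Let $\pi^\pm$ be the associated projections, and $D_{k,l}=Df^{k-l}(x_l)$. Oseledets' theorem, including its subexponential bound on angles, gives uniformly for $0\le k,l\le m$
\begin{equation}\label{osel}
\|D_{k,l}\pi^-\|\le e^{\rho(k-l)+o(L)}\quad(k\ge l),\qquad
\|D_{k,l}\pi^+\|\le e^{\rho(k-l)+o(L)}\quad(k\le l).
\end{equation}
The orbits with prescribed $\pi^-v_0=u$ and $\pi^+v_m=w$ are the solutions of the Lyapunov-Perron equation
\[
v_k=D_{k,0}u+D_{k,m}w+\sum_{0\le l<k}D_{k,l+1}\pi^-N_l(v_l)-\sum_{k\le l<m}D_{k,l+1}\pi^+N_l(v_l).
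\]
In the norm $\max_ke^{-\rho k}|v_k|$, the right side has Lipschitz constant at most $mre^{o(L)}$, which tends to zero. So there is a unique solution, and
\begin{equation}\label{apriori}
|v_k|\le e^{\rho k+o(L)}\big(|u|+e^{-\rho m}|w|\big).
\end{equation}
In particular $\Psi:v_0\mapsto(u,w)$ is a $C^1$ bijection.

The image of the tube under $\Psi$ lies in the box $|u|\le e^{-aL+o(L)}$, $|w|\le e^{-bL+o(L)}$. Conversely, fix $\gamma>0$ and take $|u|\le e^{-(a+\gamma)L}$, $|w|\le e^{-(b+\gamma)L}$. Then (\ref{apriori}) gives $\log|v_k|\le\rho k-(a+\gamma)L+o(L)$. Up to $o(L)$, this bound runs linearly from $-(a+\gamma)L$ at $k=0$ to $-(b+\gamma)L$ at $k=m$, so the orbit is in the tube. The image therefore has volume
\begin{equation}\label{box}
\exp[-aL\dim E^--bL\dim E^++o(L)].
\end{equation}

It remains to find the Jacobian of $\Psi$. Its derivative is block triangular. Up to a factor $e^{o(L)}$, we need only the determinant of $z_0\mapsto\pi^+z_m$ on $E^+$, where $z_{k+1}=(D_k+DN_k(v_k))z_k$. Apply (\ref{apriori}) to this linear equation on the interval $[0,k]$, with $u=0$. It shows that $z_0\mapsto\pi^+z_k$ is invertible and that $|z_k|\le e^{o(L)}|\pi^+z_k|$. Hence
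\[
\pi^+z_{k+1}=D_k(1+R_k)\pi^+z_k,
\]
with a linear operator $R_k$ on $E^+$ of norm at most $re^{o(L)}$. The product of the $m$ numbers $\det(1+R_k)$ tends to 1. So the Jacobian is $\exp[m\sum_{\lambda_i>\rho}\lambda_i+o(L)]$, uniformly in $v_0$. Dividing (\ref{box}) by it gives (\ref{V}), because $\lambda_i>\rho$ means $b+\lambda_i\tau>a$. \hfill$\square$

\medskip
To pass from tubes to cells we use information functions. For finite partitions, let $I(\xi)(x)=-\log\mu(\xi(x))$ and $I(\xi|\zeta)=I(\xi\vee\zeta)-I(\zeta)$, where $\vee$ denotes common refinement. Write $A\lesssim B$ if $(A-B)^+/L\to0$ in $\mu$-probability, and $A\approx B$ if this holds in both directions. We need three elementary facts.

(i) $I(\xi|\zeta\vee\zeta')\lesssim I(\xi|\zeta)$. Summing over atoms shows that the exponential of the left side minus the right side has mean at most 1. Markov's inequality gives the claim.

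(ii) Let $\xi=\bigvee_lf^{-k_l}\mathcal R_l$, with a bounded number of grids $\mathcal R_l$ of meshes $r_l$. Let $O(x)$ be the set of $y$ with $\dist(x_{k_l},y_{k_l})\le Kr_l$ for all $l$. Then $I(\xi)\approx-\log\mu(O(x))$. To see this, call two atoms neighbors if their $l$-th cells are within $Kr_l$ of each other for every $l$. Each atom has a bounded number of neighbors. The set $O(x)$ contains $\xi(x)$ and is covered by its neighbors. So $\mu(O(x))/\mu(\xi(x))$ is at least 1 and has bounded mean.

(iii) For any sets $\Gamma=\Gamma_L$ we have $I(\xi)\gtrsim-\log\mu(\Gamma\cap\xi(x))$ on $\Gamma$. Indeed, the points of $\Gamma$ with $\mu(\Gamma\cap\xi(x))\le e^{-\gamma L}\mu(\xi(x))$ have total volume at most $e^{-\gamma L}$.

Put $X=\mathcal P$, $Y=f^{-n}\mathcal Q$ and $J=I(Y|X)$. Then $I(X)=daL+O(1)$ and $I(Y)=dL+O(1)$, and $S_n$ is the conditional expectation of $J$ given $X$. Since $\mu\{J>\log\#\mathcal Q+s\}\le e^{-s}$, the functions $J/L$ are uniformly integrable. Conditional expectation given $X$ is an $L^1$ contraction, and it converges strongly to the identity as the mesh shrinks. It is therefore enough to prove both theorems for $J$ in place of $S_n$, with convergence in probability.

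\medskip\noindent{\it Proof of Theorem 1.} The idea is to reveal a rough itinerary between the initial and final cells, which confines the orbit to a tube. We then bound the information that was added, by predicting the early part of the itinerary from the initial cell and the late part from the final cell.

Fix $0<\delta<\min(a,1)$ and $\tau\in[0,t]$, and take $m\le n$ with $m/L\to\tau$. Choose a bounded number of sampling times in $[0,n]$, including $0$, $m$ and $n$, with gaps at most $\delta L/(2\log\Lambda)$. Let $\mathcal R$ be a grid of mesh $e^{-\delta L}$. Let $Z'$ and $Z''$ be the common refinements of $f^{-k}\mathcal R$ over the sampling times $k\le m$ and $k\ge m$, respectively.

By (\ref{safe}), an orbit within $Ke^{-\delta L}$ of $x_k$ at the sampling times is within $Ke^{-\delta L/2}$ in between. For each of the three partitions below, the set $O(x)$ of (ii) thus lies between two tubes that differ only in width. Since $V$ does not depend on the width, Lemma 1 gives
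\begin{align*}
I(X\vee Z'\vee Z''\vee Y)&\approx LV(a,1,t)=daL+LU(t),\\
I(X\vee Z')&\approx LV(a,\delta,\tau)=daL+L\sum_i(\delta+\lambda_i\tau-a)^+,\\
I(Z''\vee Y)&\approx LV(\delta,1,t-\tau)=dL+L\sum_i\big(\delta-\lambda_i(t-\tau)-1\big)^+ .
\end{align*}
In the last line the lemma is applied at $x_m$, which is legitimate in probability because $\mu$ and the exponents are invariant. We also used $\sum_i\lambda_i=0$ there.

The first line gives $J\lesssim LU$, and (i) gives $J\lesssim I(Y)\approx dL$. This is the upper bound. For the lower bound, the chain rule and (i) yield
\begin{align*}
I(X\vee Y)&=I(X\vee Z'\vee Z''\vee Y)-I(Z'|X\vee Y)-I(Z''|X\vee Y\vee Z')\\
&\gtrsim I(X\vee Z'\vee Z''\vee Y)-I(Z'|X)-I(Z''|Y).
\end{align*}
Consequently
\[
J\gtrsim L\Big\{U(t)-\sum_i\big[(\lambda_i\tau-a)^++(-\lambda_i(t-\tau)-1)^+\big]-2d\delta\Big\}.
\]
This holds simultaneously for any finite set of values of $\tau$, and the sum is Lipschitz in $\tau$ uniformly in $x$. Letting that set become dense in $[0,t]$ and $\delta\to0$ completes the proof. \hfill$\square$

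\medskip
Entropy falls below $LU$ only through pairs of orbits that start in one cell, separate, and meet again in a final cell. For Theorem 2 we show that, in a typical map, this happens no more often than for independent points. Random perturbations have been used in a similar way to prove dimension formulas \cite{LY,JPS} and bounds on periodic points \cite{KH}.

We first construct $G$. Cover $M$ by finitely many charts in which the volume, or the symplectic form, is standard. Let $\mathfrak g$ be the Lie algebra of traceless, or respectively infinitesimally symplectic, $d\times d$ matrices. For each large $j$ choose at most $C2^{dj}$ coordinate balls of radius $2^{-j}$, the \emph{cores of generation $j$}, such that every ball of radius $c2^{-j}$ in $M$ lies in one of them. We require the concentric ball $W$ of four times the radius to lie in the same chart.

To each core attach an independent parameter $\theta=(A,h)$. Here $A\in\mathfrak g$ and $h\in\mathbb R^d$ are independent, and uniform in the balls of radius
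\[
s_j=\sigma2^{-j^2}
\]
about zero. Put the origin at the center of the core. The vector fields $z\mapsto Az$ and $z\mapsto h$ derive from potentials linear in $\theta$, namely $(d-2)$-forms or Hamiltonians. Multiply these potentials by a rescaled cutoff supported in $W$ and equal to 1 up to radius $3\cdot2^{-j}$, and compose the two time-one maps. The result $\Phi_\theta$ preserves the volume, or the symplectic form, and is the identity outside $W$. On the core,
\[
\Phi_\theta(z)=e^Az+h .
\]

Let $G$ be the composition of all these maps, one generation after another. The $C^k$ norms of the vector fields add up to at most $C_k\sum_j2^{(d+k+1)j}s_j=O(\sigma)$. Hence the composition converges in $C^\infty$ to a diffeomorphism with the stated bounds. For small $\sigma$, all partial compositions and their inverses are 2-Lipschitz. The maps of generation $j$ together move points by $o(2^{-j})$.

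For distinct points $p,q$ of a core of generation $j$, the random pair $(\Phi_\theta p,\Phi_\theta q)$ has a density bounded by
\begin{equation}\label{density}
Cs_j^{-2d}|p-q|^{-d}.
\end{equation}
Indeed, for a unit vector $v$ the linear map $A\mapsto Av$ takes $\mathfrak g$ onto $\mathbb R^d$. On the unit ball of $\mathfrak g$, the map $A\mapsto(e^{s_jA}v-v)/s_j$ is $C^1$-close to it. Adjoining the projection on the kernel of the linear map gives an injective map with Jacobian bounded below, uniformly in $v$. So $\Phi_\theta q-\Phi_\theta p=e^A(q-p)$ has density at most $C(s_j|p-q|)^{-d}$. Given $A$, the point $\Phi_\theta p$ has density at most $Cs_j^{-d}$, and (\ref{density}) follows.

The map $g=G\circ f$ is again conservative. From now on, orbits, exponents, $\mathcal D$ and $\Lambda$ refer to $g$. For given $n$ put
\[
j=\lceil n^{1/3}\rceil,\qquad\eta=2^{-j/2}.
\]
Call a time $k\in[0,n]$ \emph{isolated} for $x$ if $\dist(x_i,x_k)>\eta$ for all other $i\in[0,n]$. For integers $\ell_0,\ell_1,\ell_2$, let $\mathcal E\subset M\times M$ be the set of pairs with
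\[
\dist(x,y)\le e^{-\ell_0},\qquad\dist(x_n,y_n)\le e^{-\ell_1},
\]
for which some $k\in[1,n]$ is isolated for both points and has $e^{-\ell_2}\le\dist(x_k,y_k)\le4^{-j}$.

\medskip\noindent{\bf Lemma 2.} {\it With probability one, for all large $n$ and all integers $0\le\ell_0,\ell_1,\ell_2\le n^2$,}
\begin{equation}\label{E}
(\mu\times\mu)(\mathcal E)\le\exp\big[-d(\ell_0+\ell_1-\ell_2)+n^{3/4}\big].
\end{equation}

\noindent{\it Proof.} For each core of generation $j$ write $G=G_1\Phi_\theta G_2$, where $G_1,G_2$ do not depend on its parameter $\theta$. Put $g_0=G_1G_2f$.

Suppose $(x,y)\in\mathcal E$, with time $k$. During step $k$, the two points enter generation $j$ at distance $O(4^{-j})$, and that generation moves them by $o(2^{-j})$. So one of its cores contains both $p=G_2fx_{k-1}$ and $q=G_2fy_{k-1}$, and $|p-q|\ge ce^{-\ell_2}$. The set $G_1W$ contains $x_k$ and $y_k$ and has diameter less than $\eta$. By isolation it contains no other point of either orbit segment. Since $\Phi_\theta W=W$, the map $\Phi_\theta$ acts trivially on both orbits at every step other than $k$. Hence
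\begin{equation}\label{frozen}
p=G_2fg_0^{k-1}x,\qquad q=G_2fg_0^{k-1}y,\qquad
\dist(H\Phi_\theta p,H\Phi_\theta q)\le e^{-\ell_1},
\end{equation}
where $H=g_0^{n-k}G_1$.

Now fix $x$, $y$, $k$, the core, and all parameters except $\theta$. Define $p,q$ by the first two equations of (\ref{frozen}), so that they do not depend on $\theta$. We need only consider the case where they lie in the core and $|p-q|\ge ce^{-\ell_2}$. The map $H$ is also independent of $\theta$, and it preserves volume. Therefore the set
\[
\{(z,z'):\dist(Hz,Hz')\le e^{-\ell_1}\}
\]
has volume at most $Ce^{-d\ell_1}$, however much $H$ stretches and folds. By (\ref{density}), the inequality in (\ref{frozen}) has probability at most $Cs_j^{-2d}e^{-d(\ell_1-\ell_2)}$.

Integrate over the other parameters and over the pairs with $\dist(x,y)\le e^{-\ell_0}$. Then sum over the $n$ times and the $C2^{dj}$ cores. The expected value of $(\mu\times\mu)(\mathcal E)$ is at most
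\[
\exp[-d(\ell_0+\ell_1-\ell_2)+O(n^{2/3})].
\]
By Markov's inequality, (\ref{E}) fails with probability at most $\exp(-n^{3/4}/2)$ for large $n$. There are $O(n^6)$ triples $(\ell_0,\ell_1,\ell_2)$, so the Borel-Cantelli lemma applies. \hfill$\square$

\medskip
Next we need enough isolated times. The argument is the one that bounds recurrence times by entropy \cite{OW}.

\medskip\noindent{\bf Lemma 3.} {\it For any conservative map, the fraction of times in $[0,n]$ that are not isolated tends to zero in probability on the set $\{\lambda_1>0\}$.}

\medskip\noindent{\it Proof.} Let $B_n$ be the set of $x$ with $\dist(x_{-k},x)\le\eta$ for some $1\le k\le n$. We show that $\mu(B_n\cap\{\lambda_1>0\})\to0$. The same statement for the inverse map handles forward returns. Invariance of $\mu$ and Markov's inequality then give the lemma.

Let $\xi$ be a partition generated by finitely many small geodesic balls, and let $\omega_i$ be the label of the atom containing $x_i$. Put
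\[
\psi=-\log\mu(\omega_0\,|\,\omega_{-1},\omega_{-2},\dots).
\]
This function is nonnegative and integrable. Let $\bar\psi$ be its Birkhoff average, and let $m=\lceil(\log n)^2\rceil$, so that $\Lambda^m\eta\le e^{-cn^{1/3}}$. Outside a set of vanishing volume, the points $x_0,\dots,x_{m-1}$ are farther than $\Lambda^m\eta$ from $\mathcal D$ and from the boundaries of the atoms. For such $x$, the inequality $\dist(x_{-k},x)\le\eta$ forces
\[
\omega_i=\omega_{i-k}\qquad(0\le i<m).
\]

Given $k$ and the past labels, exactly one word $\omega_0\dots\omega_{m-1}$ satisfies these equations. The conditional probability of the word that actually occurs is $\exp[-\sum_{i<m}\psi(x_i)]$. Hence, for $\gamma>0$, the set where the equations hold and $\sum_{i<m}\psi(x_i)\ge\gamma m$ has volume at most $e^{-\gamma m}$. Since $ne^{-\gamma m}\to0$, Birkhoff's theorem gives $\mu(B_n\cap\{\bar\psi>0\})\to0$.

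Take a refining sequence of such partitions with diameters tending to zero, and let $N$ be the invariant set where all the corresponding $\bar\psi$ vanish. We have shown that $\mu(B_n\setminus N)\to0$. On $N$ each $\psi$ vanishes almost everywhere, so each present label is a function of the past ones. If $\mu(N)>0$, the restriction of $\mu$ to $N$ therefore has zero KS entropy. By Pesin's formula, $\lambda_1=0$ almost everywhere on $N$. \hfill$\square$

\medskip\noindent{\it Proof of Theorem 2.} Fix $G$ for which Lemma 2 holds. This condition does not involve $a$, $t$ or the grids. Theorem 1 supplies the upper bound. It also supplies the lower bound if $t=0$ or $\lambda_1=0$, since then $\Delta=0$.

So let $t>0$ and $0<2\delta<\min(a,1)$. Let $\Gamma$ be the set of points that satisfy (\ref{safe}) and have fewer than $\delta L/(3\log\Lambda)$ non-isolated times. By Lemma 3, $\mu(\{\lambda_1>0\}\setminus\Gamma)\to0$. Let $T(x)$ be the tube of length $n$ with end radii $Ke^{-aL}$, $Ke^{-L}$ and width $e^{-\delta L}$.

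Suppose that $x,y\in\Gamma$ lie in the same atom of $X\vee Y$, and that $y\notin T(x)$. Let $k_1$ be the first time their separation exceeds $e^{-\delta L}$. For $0\le k<k_1$,
\[
\Lambda^{k-k_1}e^{-\delta L}\le\dist(x_k,y_k)\le e^{-\delta L}.
\]
The initial separation is less than $e^{-2\delta L}$, so $k_1>\delta L/\log\Lambda$. At each of the $\lfloor\delta L/\log\Lambda\rfloor$ times just before $k_1$, the separation lies between $e^{-2\delta L}$ and $e^{-\delta L}$, and $e^{-\delta L}\le4^{-j}$ for large $L$. By the definition of $\Gamma$, one of these times is isolated for both points. Thus $(x,y)\in\mathcal E$, with
\[
\ell_0=\lfloor aL-\log K\rfloor,\qquad\ell_1=\lfloor L-\log K\rfloor,\qquad\ell_2=\lceil2\delta L\rceil .
\]

Write $\mathcal E_x=\{y:(x,y)\in\mathcal E\}$. We have proved that, for $x\in\Gamma$,
\[
\mu\big(\Gamma\cap(X\vee Y)(x)\big)\le\mu(T(x))+\mu(\mathcal E_x).
\]
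Lemma 1 gives $-\log\mu(T(x))\approx daL+LU$. Lemma 2 and Markov's inequality give $-\log\mu(\mathcal E_x)\gtrsim d(a+1-2\delta)L$. By (iii), on $\{\lambda_1>0\}$,
\[
J=I(X\vee Y)-I(X)\gtrsim L\min\{U,\ d-2d\delta\}.
\]
Letting $\delta\to0$ completes the proof. \hfill$\square$

\medskip
We can now go through the kinds of systems simulated in \cite{LB}, with $a=1$. The baker's map and the two-dimensional generalized cat maps are conservative in our sense, even when they are discontinuous. They have a constant exponent $\lambda$, so $S_n=\min(\lambda n,2L)+o(L)$. The generalized cat maps realize every $\lambda>0$, and the identity realizes $\lambda=0$. Their products therefore attain (\ref{pairs}) for every paired spectrum.

For the standard map, at every value of its parameter, the averaged entropy is
\[
L\int\min\{\lambda_1(x)t,\ 2\}\,d\mu+o(L).
\]
Its initial slope is the KS entropy, and regular islands contribute nothing at this order. Recent preprints announce that this KS entropy is positive at large parameters \cite{std}. The formula does not depend on that result.

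Next consider a toral automorphism $f\in GL(d,\mathbb Z)$ whose characteristic polynomial is irreducible over $\mathbb Q$. It obeys (\ref{law}) for every $a$, without perturbation. Irreducibility plays a similar role for dissipation times \cite{FW}. To prove the claim, choose eigen-coordinates $\phi_1,\dots,\phi_d$ that are Galois conjugate linear forms with algebraic integer coefficients. For a nonzero integer vector $k$, the product $\prod_i\phi_i(k)$ is a nonzero integer. A region $\{|\phi_i|\le R_i\}$, with equal $R_i$ for complex conjugate forms, can be covered by $C(1+\prod_iR_i)$ scaled copies whose coordinate diameters have product less than 1. Each copy contains at most one integer vector.

If $x+v$ lies in the same atom of $X\vee Y$ as $x$, then $|v|\le Ke^{-aL}$ and $|f^nv-k|\le Ke^{-L}$ for some integer vector $k$. This $k$ lies in the region with $R_i=C\max(e^{\lambda_in-aL},e^{-L})$, so it has at most $e^{(U-d)^+L+o(L)}$ possible values. For each value, the vectors $v$ fill a volume at most
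\[
C\prod_i\min(e^{-aL},e^{-L-\lambda_in})=e^{-(da+U)L+o(L)} .
\]
Hence $J\ge L\min(U,d)-o(L)$, which matches the upper bound of Theorem 1.

Finally, the coupled standard maps of \cite{LB} are symplectic and conservative in our sense. Theorem 1 proves the slope $\kappa$ up to $n=2L/\lambda_1$, for any coupling. By then the entropy is at least half its equilibrium value $4L$. After almost any perturbation of the kind constructed above, the slope persists until $n=4L/\kappa$. A single $\kappa$ thus governs even arbitrarily weakly coupled subsystems, provided the coupling is typical and is held fixed while the grid is refined.

Several questions remain. Our error $o(L)$ comes with no rate. It does not resolve transients of bounded duration, or the corrections due to intermittency found at moderate $L$ in \cite{FPV}. For a specified nonlinear map in more than two dimensions, the theorems do not say where between the bounds (\ref{bounds}) the entropy lies after $t_*$. Our count of cells concerns those that carry the probability, and we make no claim about the number of all nonempty cells. It would also be interesting to let the coupling vanish as a power of the cell size, and to find the curves that then interpolate between the two bounds.

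\end{document}
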